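\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\DsR}{\Delta_{\mathrm{sR}}}

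\begin{document}

\title[Quantum limits of contact sub-Laplacians]{Quantum limits of perturbed contact sub-Laplacians in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study eigenfunctions of perturbed sub-Riemannian Laplacians on a closed contact manifold of any dimension, carrying an arbitrary metric. We split the mass that they lose at infinity in the cotangent bundle into components indexed by the Landau levels and by a simplex. Each component is invariant under an explicit vector field, outside a nowhere dense set determined by the resonances of order at most $4$ between the frequencies of the metric. This set is empty in dimension $3$. We show by an example with exact eigenfunctions that it cannot be removed in dimension $5$, even if the only resonance has order $4$. We also deduce a quantum ergodicity theorem for metrics with variable frequencies.
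\end{abstract}

\maketitle

\section{Introduction}

Let $(\M,\alpha)$ be a closed connected contact manifold of dimension $2d+1\geq3$, with Reeb vector field $X$ and contact distribution $D=\ker\alpha$. Fix a smooth metric $g$ on $D$ and a smooth positive density $\vol$ on $\M$. The sub-Riemannian Laplacian is given by $-\DsR=\sum u_i^*u_i$, where $(u_i)$ is any local orthonormal frame of $D$. Writing $d\alpha|_D=g(J\cdot,\cdot)$, we denote by $\pm i\omega_j$ the eigenvalues of $J$. The \emph{frequencies} $0<\omega_1\leq\dots\leq\omega_d$ are continuous functions on $\M$, and so are the \emph{Landau levels}
$$\Lambda_k:=\sum_{j=1}^d(2k_j+1)\,\omega_j,\qquad k\in\Z_+^d.$$
Given $Q,W\in C^\infty(\M,\R)$, we consider the operator
\begin{equation}\label{e:P}
P_h:=-h^2\DsR+\frac{h^2}{2i}\big(QX-(QX)^*\big)+W,\qquad 0<h\leq1.
\end{equation}
Our standing assumption is
\begin{equation}\label{e:H}
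|Q(q)|\neq\Lambda_k(q)\quad\text{for all }q\in\M\text{ and }k\in\Z_+^d.
\end{equation}
This is the Rockland condition, which characterizes the maximal hypoellipticity of $P_h$ (see Appendix~\ref{a:apriori}). It does not force $P_h$ to be bounded from below.

\subsection{Quantum limits and loss of mass}
We study sequences of smooth functions satisfying, along some sequence $h\to0^+$,
\begin{equation}\label{e:eigen}
P_h\psi_h=\lambda_h\psi_h,\qquad\|\psi_h\|_{L^2}=1,\qquad\lambda_h\to\lambda_0\in\R.
\end{equation}
After extraction, $|\psi_h|^2\vol$ converges weakly to a probability measure $\nu$, called a \emph{quantum limit}, and $(\psi_h)$ has a semiclassical measure $w$ on $T^*\M$. The latter is finite, carried by $\{g^*+W=\lambda_0\}$ and invariant under the Hamiltonian flow of $g^*+W$ \cite[Ch.~5]{Zw}. Here $g^*$ is the cometric. As this energy layer is not compact, the projection $\pi_*w$ of $w$ on $\M$ may be smaller than $\nu$. We want to describe the nonnegative measure
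$$\nu_\infty:=\nu-\pi_*w.$$

\subsection{Decomposition of $\nu_\infty$ and invariance of its components}
For a smooth function $f$, let $\Omega_f$ be the section of $D$ such that $d\alpha(\Omega_f,\cdot)=df$ on $D$. Then
$$X_f:=fX-\Omega_f$$
is the contact vector field with Hamiltonian $f$: the Lie derivative of $\alpha$ along $X_f$ is $X(f)\alpha$. Outside the turning set $\cZ:=\{W=\lambda_0\}$, we attach to a function $F$ the vector field
\begin{equation}\label{e:Y}
Y_F:=F\big(X+\Omega_{\ln|\lambda_0-W|}\big)-\Omega_F .
\end{equation}

Arnaiz and Rivi\`ere \cite[Th.~1.1]{AR} considered the unit tangent bundle of a surface with its Sasaki metric, where $d=1$ and $\omega_1=1$. For $\|Q\|_{C^0}<1$ and $\lambda_0>\max W$, they wrote $\nu_\infty$ as the sum of a measure invariant under $Y_1$ and of measures invariant under the fields $Y_{\pm(2k+1)+Q}$. When $d\geq2$, several oscillators share the energy. Their frequencies vary from point to point, so the Landau levels cross and resonances appear. We show that only finitely many resonances matter. Set
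\begin{equation}\label{e:R}
\cR:=\bigcup_{\ell\in\Z^d,\ 0<|\ell|\leq4}\partial\{q\in\M:\ \ell\cdot\omega(q)=0\},\qquad|\ell|:=\sum_j|\ell_j|.
\end{equation}
This set is closed and nowhere dense. Outside $\cR$ the frequencies have locally constant multiplicities, hence they are smooth. Let $\Theta:=\{\theta\in\R_+^d:\sum\theta_j=1\}$. Our main result is the following.

\begin{theo}\label{t:main}
Assume \eqref{e:H} and let $\lambda_0\in\R$. For every sequence \eqref{e:eigen},
\begin{equation}\label{e:dec}
\nu_\infty=\nu_\cZ+\int_\Theta\overline\nu_\theta\,d\varrho(\theta)+\sum_{k\in\Z_+^d}\big(\nu_k^++\nu_k^-\big),
\end{equation}
where $\nu_\cZ$ is the restriction of $\nu_\infty$ to $\cZ$, where $\varrho$, $\overline\nu_\theta$ and $\nu_k^\pm$ are finite nonnegative measures, and where the following holds.
\begin{enumerate}
\item For every $k\in\Z_+^d$, $\varrho$-almost every $\theta$ and every $a\in C^1_c(\M\setminus(\cZ\cup\cR))$,
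\begin{equation}\label{e:inv}
\int Y_{\theta\cdot\omega}(a)\,d\overline\nu_\theta=0\qquad\text{and}\qquad\int Y_{\pm\Lambda_k+Q}(a)\,d\nu_k^\pm=0 .
\end{equation}
\item For every $a\in C^\infty(\M)$, one has $\int X_a(W)\,d\nu_\cZ=0$. In particular $\nu_\cZ=0$ if $W$ has positive derivative on $\cZ$ along some contact vector field.
\end{enumerate}
\end{theo}

The measures $\nu_k^\pm$ come from oscillations at frequency $h^{-2}$ along $X$. The measures $\overline\nu_\theta$ come from frequencies between $h^{-1}$ and $h^{-2}$.

\begin{rema}
The set $\cR$ is empty in each of the following cases:
\begin{itemize}
\item $d=1$;
\item the ratios $\omega_i/\omega_j$ are constant, resonant or not, as for contact metric structures and strictly pseudoconvex CR manifolds;
\item there is no resonance of order at most $4$, which is an open condition in the $C^0$ topology.
\end{itemize}
Thus, already for $d=1$, Theorem~\ref{t:main} extends \cite[Th.~1.1]{AR} to all contact manifolds and metrics, and to the whole range \eqref{e:H}. The identity in (2) generalizes \cite[Th.~7.1]{AR}. Writing it with contact vector fields shows that convex hypersurfaces, in the sense of Giroux, carry no mass. Since surfaces are generically convex \cite{Gi}, one gets $\nu_\cZ=0$ for generic $W$ when $d=1$ and $\lambda_0$ is fixed.
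\end{rema}

One would like \eqref{e:inv} to hold across $\cR$ as well. This is false, even for the unperturbed operator, and the order $4$ in \eqref{e:R} cannot be lowered.

\begin{theo}\label{t:counter}
There is a smooth metric on a Heisenberg nilmanifold of dimension $5$ with the following properties. Its frequencies are simple, and their only resonance of order at most $4$ is $3\omega_1=\omega_2$. For $Q=W=0$ and $\lambda_h=1$, there is a sequence \eqref{e:eigen} such that $\nu_\infty$ has no decomposition \eqref{e:dec} in which \eqref{e:inv} holds for all $a\in C^1(\M)$.
\end{theo}

What survives across $\cR$, for every metric, is a conservation law for the total measure $\nu_\infty$ (Proposition~\ref{p:conservation}).

Theorem~\ref{t:main} also yields quantum ergodicity. When $W=0$, the field $Y_F=X_F$ is the Reeb field of $\alpha/F$. It preserves the probability measure $m_F$ proportional to $|F|^{-d-1}|\alpha\wedge(d\alpha)^d|$.

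\begin{theo}\label{t:QE}
Assume that $W=0$, $|Q|<\Lambda_0$ and $\cR=\emptyset$, and that $X_F$ is ergodic for $m_F$ whenever $F=\pm\Lambda_k+Q$. Let $(\psi_j)_{j\geq1}$ be an orthonormal eigenbasis of $P_1$, ordered by increasing eigenvalues. Then, along a subsequence of density one, all the accumulation points of $|\psi_j|^2\vol$ lie in the closed convex hull $\mathcal K$ of the measures $m_{\pm\Lambda_k+Q}$.
\end{theo}

The elements of $\mathcal K$ have smooth positive densities, and $\mathcal K$ is a single point if $\omega$ and $Q$ are constant. The ergodicity assumption holds if $X$ is Anosov and if $\omega$ and $Q$ are $C^2$-close enough to constants.

\subsection{Related results and remaining questions}
For $d=1$ and $Q=W=0$, the invariance of $\nu_\infty$ under the Reeb flow and quantum ergodicity are due to Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{CHT}. The splitting into levels and the vector fields \eqref{e:Y} were found in \cite{AR}. Further invariance properties for periodic Reeb flows appear in \cite{Ri}, and the Martinet case is treated in \cite{Ar}.

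The results known to us in higher dimension concern constant frequencies. Fermanian-Kammerer and Fischer \cite{FF} studied groups of Heisenberg type. Letrouit \cite{Le} proved Reeb invariance on flat Heisenberg quotients. He also obtained a disintegration over a simplex, similar to the one in \eqref{e:dec}, on products of Heisenberg manifolds. Benedetto \cite{Be} proved quantum ergodicity for contact metric structures, which is the case $\omega_1=\dots=\omega_d=1$, $Q=0$ of Theorem~\ref{t:QE}.

Our proof rests on two facts. First, the commutator of $P_h$ with a contact vector field is bounded on eigenfunctions, and this gives the conservation law directly. Second, outside $\cR$, enough actions of the oscillators are conserved to the precision needed to separate the components. We get this from a Birkhoff normal form. Such normal forms go back to Melrose \cite{Me} in the contact setting, and they were developed in \cite{CHT} and, for magnetic Laplacians, in \cite{RV,Mo}. We work in an algebra that is an elementary semiclassical variant of the classes of Boutet de Monvel \cite{Bo}. The use of ladder operators to locate the limit measure comes from \cite{AR}. The convexity argument behind Theorem~\ref{t:QE} is in the spirit of \cite{Ze}.

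Two questions are left open. We do not determine which invariant measures are attained by eigenfunctions. We also do not describe how the levels exchange mass on $\cR$, beyond the conservation law.

\subsection{Organization of the article}
Section~\ref{s:conv} sets up the symbolic calculus. Section~\ref{s:limit} defines the limit object and proves the commutator identity used afterwards. Its support is studied in Section~\ref{s:support}. The normal form is built in Section~\ref{s:normal} and applied in Section~\ref{s:inv}. Theorems~\ref{t:main}, \ref{t:QE} and~\ref{t:counter} are proved in Sections~\ref{s:proof}, \ref{s:QE} and~\ref{s:example} respectively. Appendix~\ref{a:apriori} contains the a priori estimates.

\section{Geometric and semiclassical conventions}\label{s:conv}

\subsection{Darboux coordinates and adapted bases}
Near any point there are coordinates $(x,y,t)\in\R^d\times\R^d\times\R$ in which $\alpha=dt-\sum x_jdy_j$. Then $X=\partial_t$, and $D$ is spanned by
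$$Z_j=\partial_{x_j},\qquad Z_{d+j}=\partial_{y_j}+x_j\partial_t\qquad(1\leq j\leq d).$$
These are the left-invariant fields of the Heisenberg group. One has $[Z_i,Z_j]=\epsilon_{ij}X$, where $\epsilon=\left(\begin{smallmatrix}0&I\\-I&0\end{smallmatrix}\right)$, and $\Omega_f=\sum\epsilon_{ij}Z_i(f)Z_j$. In particular $\Omega_f(a)=-\Omega_a(f)$.

A basis $(e_i)$ of $D_q$ is \emph{symplectic} if $d\alpha(e_i,e_j)=-\epsilon_{ij}$. It is \emph{adapted} if moreover it is orthogonal and $|e_j|^2=|e_{d+j}|^2=1/\omega_j$. Adapted bases exist at every point. They can be chosen smoothly near any point around which the multiplicities of the frequencies are constant. Partitioning $\M$ according to these multiplicities, we also fix a Borel choice of adapted bases on all of $\M$.

We write $\{A,B\}:=\frac ih[A,B]$ and
$$\zeta_i:=\tfrac hiZ_i,\qquad\sigma:=\tfrac hiX,\qquad E:=h\sigma,$$
so that
\begin{equation}\label{e:rel}
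\{\zeta_i,f\}=Z_if,\qquad\{\sigma,f\}=Xf,\qquad\{\zeta_i,\zeta_j\}=\epsilon_{ij}\sigma,\qquad\{\sigma,\zeta_i\}=0 .
\end{equation}

\subsection{Differential operators and their symbols}
Let $\cD$ be the algebra generated by $h$, by $C^\infty(\M)$ and by the operators $\frac hiZ$, where $Z$ is a section of $D$. It contains $E$ and $P_h$. In a Darboux chart, its elements are uniquely written as finite sums $\sum a_{\gamma jl}(q)\zeta^\gamma E^jh^l$. Hence $\cA:=\cD/h\cD$ is the algebra of sections of a bundle of algebras $\cU_q$. The fiber $\cU_q$ is generated by a central element $E$ and by elements $\zeta(u)$, linear in $u\in D_q$, subject to
$$[\zeta(u),\zeta(u')]=i\,d\alpha(u,u')E.$$
It has an involution fixing these generators, which corresponds to the adjoint in $\cD$. In an adapted basis, the class of $P_h$ is
\begin{equation}\label{e:p}
\bp=\omega\cdot n+EQ+W,\qquad n_j:=\zeta(e_j)^2+\zeta(e_{d+j})^2 .
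\end{equation}
The elements $E,n_1,\dots,n_d$ commute.

Commutators in $\cU_q$ are uniquely divisible by $E$, so we may set $\delta_ab:=iE^{-1}[a,b]=-\delta_ba$. We call $m=\sum m^{ij}\zeta(e_i)\zeta(e_j)$ \emph{quadratic} if $(m^{ij})$ is real and symmetric. The derivation $\delta_m$ then kills $E$ and acts on the generators $\zeta(u)$ through an element of $\mathfrak{sp}(D_q)$. Every element of $\mathfrak{sp}(D_q)$ arises from a unique $m$. With $z_j:=\zeta(e_j)+i\zeta(e_{d+j})$ and $\bar z_j:=z_j^*$, one has
\begin{equation}\label{e:ladder}
z_j\bar z_j=n_j-E,\qquad\bar z_jz_j=n_j+E,\qquad\delta_{n_j}z_j=2iz_j,\qquad\delta_{n_j}\bar z_j=-2i\bar z_j .
\end{equation}

\subsection{Expansions in powers of $\sigma$}
We now work on $\R^{2d+1}$, with coefficients in $\mathcal C:=\C+C_c^\infty(\R^{2d+1})$. The Fourier multiplier $\rho:=(\sigma+i)^{-1}$ has norm $1$, commutes with the $\zeta_i$, and satisfies $\{\rho,f\}=-\rho X(f)\rho$. Let $\cB^0$ be the algebra of operators on the Schwartz space generated by $\mathcal C$, $h$, $\rho$ and the $\zeta_i$. For $s\in\Z$, set $\cB^s:=\cB^0\rho^{-s}$.

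Since $[X,\cdot]$ preserves $\cB^0$, we have $\rho\cB^0=\cB^0\rho$, and so $\cB^s\cB^{s'}\subset\cB^{s+s'}$. Note that $\sigma\in\cB^1$ and that $h=(E+ih)\rho\in\cB^{-1}$. By \eqref{e:rel} and the Leibniz rule, $\{\cB^s,\cB^{s'}\}\subset\cB^{s+s'+1}$. Moving the $\zeta_i$ to the right, we see that
\begin{equation}\label{e:order}
\text{every element of }\cB^0\text{ is a finite sum of terms }T\zeta_{i_1}\cdots\zeta_{i_r},\quad\|T\|_{L^2\to L^2}=O(1).
\end{equation}

\begin{lemm}
Modulo $\cB^{-1}$, every element of $\cB^0$ equals a unique finite sum $\sum a_{\gamma j}\zeta^\gamma E^j$ with $a_{\gamma j}\in\mathcal C$.
\end{lemm}

\begin{proof}
Existence follows from \eqref{e:rel}, because $h,\rho\in\cB^{-1}$. Suppose that such a sum belongs to $\cB^{-1}=\cB^0\rho$. Conjugate it by the left translation to a point $q$ and by the dilation $(x,y,t)\mapsto(hx,hy,h^2t)$. Then $\zeta_i$ and $E$ become $-iZ_i$ and $-iX$, while $\rho$ becomes $h(-iX+ih)^{-1}$, which tends strongly to $0$. Letting $h\to0$ and using \eqref{e:order}, we get $\sum a_{\gamma j}(q)(-iZ)^\gamma(-iX)^j=0$ on the Schwartz space. Thus all $a_{\gamma j}(q)$ vanish.
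\end{proof}

Let $\cF^s$ be the projective limit of the spaces $\cB^s/\cB^{s-N}$, $N\to\infty$. The product and the bracket extend to $\cF:=\bigcup\cF^s$, where $\sigma$ is invertible. Each $A\in\cF^s$ has a unique expansion
$$A=\sum_{r\leq s}A_r\sigma^r,\qquad A_r=\sum_{\rm finite}a_{r\gamma j}\,\zeta^\gamma E^j.$$
We call $A_s$, seen as a section of $\cU$, the \emph{$s$-symbol} of $A$. Symbols are multiplicative. If $A\in\cF^s$ and $B\in\cF^{s'}$ have symbols $a$ and $b$, then the $(s+s'+1)$-symbol of $\{A,B\}$ is $\delta_ab$, because $h=E\sigma^{-1}$. The product does not enlarge the supports of the coefficients, since $\sigma^{-1}f=\sum_{l\geq0}(ih)^l(X^lf)\sigma^{-1-l}$.

Finally, let $\cF^{s,m}$ be the set of those $A\in\cF^s$ all of whose terms satisfy $|\gamma|+j+r\leq m$. The index $m$ is the usual order of an operator, and \eqref{e:rel} gives
\begin{equation}\label{e:bifilt}
\cF^{s,m}\cF^{s',m'}\subset\cF^{s+s',m+m'},\qquad\{\cF^{s,m},\cF^{s',m'}\}\subset\cF^{s+s'+1,m+m'-1}.
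\end{equation}
When working in a relatively compact Darboux chart $O$, we extend the coefficients of $P_h$ from $O$ to elements of $\mathcal C$. Then $P_h\in\cF^{0,2}$, and its $0$-symbol on $O$ is $\bp$.

\section{The limit functional at infinity}\label{s:limit}

Fix a sequence \eqref{e:eigen}. By Lemma~\ref{l:apriori}, $\|A\psi_h\|=O(1)$ for every $A\in\cD$. After a diagonal extraction, $\langle A\psi_h,\psi_h\rangle$ thus converges for every $A\in\cD$, and the limit depends only on the class $a\in\cA$ of $A$. We write $a^\cl$ or $A^\cl$ for the ordinary semiclassical principal symbol of $A$, which is bounded on $\supp w$. We define
$$\Gamma(a):=\lim_{h\to0}\langle A\psi_h,\psi_h\rangle-\int a^\cl\,dw .$$

\begin{lemm}\label{l:Gamma}
For all $a\in\cA$ and $f\in C^\infty(\M)$,
$$\Gamma(a^*a)\geq0,\qquad\Gamma\big(a(\bp-\lambda_0)\big)=0,\qquad\Gamma(f)=\int f\,d\nu_\infty.$$
Moreover there is $C>0$ such that $\Gamma(E^{2N})\leq C^{2N}$ for all $N$.
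\end{lemm}

\begin{proof}
The sequence $A\psi_h$ has semiclassical measure $|a^\cl|^2w$, whose mass is at most $\lim\|A\psi_h\|^2$. This gives positivity. The two equalities follow from the definitions. Since $[P_h,E^N]\in h\cD$, estimate \eqref{e:Eest} applied to $E^N\psi_h$ gives $\lim\|E^N\psi_h\|\leq C^N$ by induction.
\end{proof}

By the Cauchy--Schwarz inequality, $f\mapsto\Gamma(fa)$ is continuous on $L^2(\nu_\infty)$. Applying this to countably many local sections, we obtain a measurable family of linear forms $\Gamma_q$ on $\cU_q$ such that
$$\Gamma(a)=\int_\M\Gamma_q(a(q))\,d\nu_\infty(q).$$
For almost every $q$, the form $\Gamma_q$ is positive, satisfies $\Gamma_q(1)=1$, and vanishes on $\cU_q(\bp-\lambda_0)$.

All the dynamical information will come from the next lemma.

\begin{lemm}\label{l:key}
Let $O$ be a Darboux chart and let $B\in\cF^1$ satisfy $B=\phi B\phi$ for some $\phi\in C_c^\infty(O)$. If $\{P_h,B\}$ belongs to $\cF^0$, then its $0$-symbol $c$ satisfies $\Gamma(c)=0$.
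\end{lemm}

\begin{proof}
Choose $B'\in\cB^1$ equal to $B$ modulo $\cF^{-2}$, and set $B'':=\phi B'\phi$. This operator acts on $C^\infty(\M)$, and $C:=\{P_h,B''\}$ is an element of $\cB^0$ with symbol $c$. By \eqref{e:eigen}, $\langle C\psi_h,\psi_h\rangle=0$.

Write $C=C_0+C_1$, where $C_0\in\cD$ represents $c$ and $C_1\in\cB^{-1}$, both having kernels compactly supported in $O\times O$. The operators $C_1$, $\zeta_iC_1$ and $\sigma C_1$ belong to $\cB^0$. By \eqref{e:order} and Lemma~\ref{l:apriori}, $C_1\psi_h$ is therefore bounded in the semiclassical Sobolev space $H^1_h$. Let $\chi$ be a smooth compactly supported cutoff equal to $1$ near $0$. Then
$$\langle C_1\psi_h,\psi_h\rangle=\langle\chi(-ih\nabla/R)\,C_1\psi_h,\psi_h\rangle+O(R^{-1}).$$
The generators of $\cB^0$ are semiclassical pseudodifferential operators, so the first term on the right tends to $\int\chi(p/R)C_1^\cl\,dw$. As $C_1^\cl$ is bounded on $\supp w$, we may let $R\to\infty$. We obtain
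$$0=\Gamma(c)+\int C^\cl\,dw .$$

It remains to see that the last integral vanishes. Let $H$ be the Hamiltonian vector field of $g^*+W$, and let $b$ and $s$ be the principal symbols of $B''$ and $\sigma$. Then $C^\cl=H(b)$. On $\supp w$, the functions $H(b)$, $H(s)$ and $b/(1+|s|)$ are bounded, and $s$ is proper. With a cutoff $\chi$ on $\R$, the invariance of $w$ gives
$$\int\chi(s/R)H(b)\,dw=-\int R^{-1}\chi'(s/R)H(s)\,b\,dw .$$
The integrand on the right is uniformly bounded and tends pointwise to $0$ as $R\to\infty$. Since $w$ is finite, $\int H(b)\,dw=0$.
\end{proof}

\begin{coro}\label{c:fast}
For almost every $q$, one has $\Gamma_q\circ\delta_\bp=0$.
\end{coro}

\begin{proof}
Apply Lemma~\ref{l:key} to $B=A\sigma^{-1}$, where $A\in\cD$ is compactly supported in a chart.
\end{proof}

\section{Support of the lifted measure}\label{s:support}

We write $v=(E,n)\in\R\times\R^d$ and $F_v:=\omega\cdot n+EQ$, which is a function on $\M$. Consider the closed cone
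$$\mathbb F:=\big\{v:\ E\neq0,\ n_j/|E|\in2\Z_++1\text{ for all }j\big\}\cup\big(\{0\}\times\R_+^d\big).$$
By \eqref{e:H}, $F_v$ vanishes nowhere if $v\in\mathbb F\setminus\{0\}$. By compactness, there is $C$ such that
\begin{equation}\label{e:coercive}
|v|\leq C|F_v(q)|\qquad(v\in\mathbb F,\ q\in\M).
\end{equation}

\begin{prop}\label{p:support}
For $\nu_\infty$-almost every $q$, there is a unique compactly supported probability measure $\mu_q$ on $\R^{1+d}$ such that $\Gamma_q(b(E,n))=\int b\,d\mu_q$ for all polynomials $b$. It is carried by
$$\{v\in\mathbb F:\ F_v(q)=\lambda_0-W(q)\}.$$
\end{prop}

\begin{proof}
By Lemma~\ref{l:Gamma}, $\sum_N(2C)^{-2N}\Gamma_q(E^{2N})$ is finite for almost every $q$. Fix such a point. Equip $\C[E,n]$ with the seminorm $\|b\|^2=\Gamma_q(b^*b)$ and divide by its kernel. Then $E$ and the $n_j$ act as commuting symmetric operators.

The sequence $N\mapsto\|E^Nb\|$ is log-convex, and
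$$\|E^Nb\|^2\leq\|b^*b\|\,\|E^{2N}\|=O\big((2C)^{2N}\big).$$
Hence $\|Eb\|\leq2C\|b\|$. Each $n_j$ is nonnegative, being a sum of two squares in $\cU_q$, and $\omega\cdot n$ acts as $\lambda_0-W-QE$. So the $n_j$ are bounded too. We let $\mu_q$ be the joint spectral measure of the vector $1$. It is carried by $\{n\geq0,\ F_v(q)=\lambda_0-W(q)\}$.

By \eqref{e:ladder} and induction,
$$z_j^N\bar z_j^N=\prod_{l=0}^{N-1}\big(n_j-(2l+1)E\big),\qquad\bar z_j^Nz_j^N=\prod_{l=0}^{N-1}\big(n_j+(2l+1)E\big).$$
Since $\Gamma_q(b^*z_j^N\bar z_j^Nb)\geq0$ for every polynomial $b$, the first product is nonnegative on $\supp\mu_q$, and likewise for the second. Suppose that $E\neq0$ and $n_j/|E|\notin2\Z_++1$. Then one of the products is negative for the first $N$ such that $n_j<(2N-1)|E|$. Thus $\supp\mu_q\subset\mathbb F$.
\end{proof}

We define the lift of $\nu_\infty$ to $\M\times\R^{1+d}$ by
$$d\mu_\infty(q,v):=d\mu_q(v)\,d\nu_\infty(q).$$
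By \eqref{e:coercive}, it is carried by $\{|v|\leq C|\lambda_0-W(q)|\}$, and so it has compact support.

\section{Normal form and adiabatic invariants}\label{s:normal}

Let $U$ be a connected component of $\M\setminus\cR$. For $|\ell|\leq4$, the function $\ell\cdot\omega$ vanishes either everywhere or nowhere on $U$. Let $L_U\subset\R^d$ be the span of the vectors $\ell$ of the first kind. Then $\omega(q)\in L_U^\perp$ for $q\in U$. If $\eta\in L_U^\perp$, then $\eta_i=\eta_j$ whenever $\omega_i=\omega_j$ on $U$. Therefore $\eta\cdot n$ is a smooth section over $U$, independent of the adapted basis.

\begin{prop}\label{p:normal}
Every point of $U$ has a Darboux chart $O\subset U$ with the following property. For a suitable extension of $P_h$ and for every $\eta\in L_U^\perp$, there is $I_\eta\in\cF^{-1}$ whose symbol on $O$ is $\eta\cdot n$ and such that
$$\{P_h,I_\eta\}\in\cF^{-3}.$$
\end{prop}

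A general element of $\cF^{-1}$ has its bracket with $P_h$ in $\cF^0$, so we must gain three orders. In this section we write $n_j^0=\zeta_j^2+\zeta_{d+j}^2$ and $z_j=\zeta_j+i\zeta_{d+j}$, using the Darboux frame. We set $J_\eta:=(\eta\cdot n^0)\sigma^{-1}$.

\subsection{Guiding centers}
Let $\varsigma_i:=-\sum_j\epsilon_{ij}\zeta_j\sigma^{-1}$. We deform a function $f\in\mathcal C$ into
$$\tilde f:=f+\sum_i(Z_if)\,\varsigma_i+\frac12\sum_{i,j}(Z_iZ_jf)\,\varsigma_i\varsigma_j\ \in\cF^{0,0}.$$
We call \emph{monomial of weight $s$} an element $T=\tilde f\,z^\beta\bar z^{\beta'}E^j\sigma^s$.

\begin{lemm}\label{l:monomial}
For such a monomial and every $\eta\in\R^d$,
$$\{J_\eta,T\}=2i\,\eta\cdot(\beta-\beta')\,T\mod\cF^{s-3}.$$
\end{lemm}

\begin{proof}
The element $J_\eta$ commutes with $E$ and $\sigma$, and one has exactly $\{J_\eta,z_j\}=2i\eta_jz_j$ and $\{J_\eta,\bar z_j\}=-2i\eta_j\bar z_j$. It is thus enough to show that $\{J_\eta,\tilde f\}\in\cF^{-3}$. From $\{\zeta_k,\varsigma_i\}=-\delta_{ik}$ we get
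$$\{\zeta_k,\tilde f\}=\frac12\sum_i\big([Z_k,Z_i]f\big)\varsigma_i=\frac12X(f)\,\zeta_k\sigma^{-1}\mod\cF^{-2}.$$
Also $\{\sigma^{-1},\tilde f\}=-X(f)\sigma^{-2}$ modulo $\cF^{-3}$. By the Leibniz rule,
$$\{\zeta_k^2\sigma^{-1},\tilde f\}=\left(\tfrac12+\tfrac12-1\right)X(f)\,\zeta_k^2\sigma^{-2}=0\mod\cF^{-3}.\qedhere$$
\end{proof}

\subsection{Proof of Proposition~\ref{p:normal}}
We first conjugate the symbol of $P_h$ to a diagonal one, and then remove the nonresonant terms at the next two orders.

\emph{Step 1: diagonalization.} Choose a smooth adapted frame $(e_i)$ near the given point. The symplectic group is connected. Hence, on a small neighborhood $O'\subset U$, the automorphism $\zeta(e_i)\mapsto\zeta_i$ of $\cU_q$ is a finite product of automorphisms $\exp\delta_{m(q)}$, with $m$ smooth and quadratic. Take a smooth map $\R^{2d+1}\to O'$ that is the identity on a smaller neighborhood $O$ and is constant outside a compact set. Compose with it the frequencies and the coefficients of $P_h$, of the $e_i$ and of these $m$. All of them now belong to $\mathcal C$, and the pointwise relations between them hold everywhere.

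For $G=m\sigma^{-1}\in\cF^{-1,1}$, the derivation $\ad G:=\{G,\cdot\}$ preserves each $\cF^{s,m'}$ by \eqref{e:bifilt}. In terms of the expansion $A=\sum A_r\sigma^r$, the equation $\dot A=\{G,A\}$ reads
$$\dot A_r=\delta_mA_r+\big(\text{terms involving only the }A_{r'},\ r'>r\big).$$
Here $\delta_m$ acts pointwise on a space of finite dimension. This triangular system has a unique solution, which defines $e^{\ad G}$ on $\cF^{s,m'}$. By uniqueness, $e^{\ad G}$ is invertible and preserves products and brackets. It acts on symbols as $\exp\delta_m$.

Applying finitely many such maps to $P_h$, we obtain $P'\in\cF^{0,2}$ with symbol $\bp_0=\omega\cdot n^0+EQ+W$. Thus
$$P'=P_0\mod\cF^{-1,2},\qquad P_0:=\sum_j\tilde\omega_jn_j^0+\tilde QE+\tilde W .$$

\emph{Step 2: two Birkhoff steps.} Call a monomial \emph{resonant} if $\beta-\beta'\in L_U$. By \eqref{e:ladder}, $P_0$ is a sum of resonant monomials of weight $0$.

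Let $s\in\{-1,-2\}$, and suppose that $P'$ is a sum of resonant monomials plus a remainder in $\cF^{s,2}$. Modulo $\cF^{s-1,2}$, this remainder is a finite sum of monomials $T\in\cF^{s,2}$ of weight $s$. They satisfy
$$|\beta|+|\beta'|\leq2-s\leq4.$$
Therefore $\omega\cdot(\beta-\beta')$ vanishes nowhere if $T$ is not resonant. Set
$$G:=\sum_{T\text{ not resonant}}\frac1{2i\,\omega\cdot(\beta-\beta')}\,T\sigma^{-1}\ \in\cF^{s-1,1}.$$
The series $e^{\ad G}$ converges in $\cF$ and acts trivially on symbols. Moreover $e^{\ad G}P'=P'+\{G,P'\}$ modulo $\cF^{s-1,2}$. Since $\delta_{\bp_0}$ multiplies the symbol of $T$ by $2i\,\omega\cdot(\beta-\beta')$, the term $\{G,P'\}$ cancels the nonresonant monomials modulo $\cF^{s-1,2}$. So $e^{\ad G}P'$ is a sum of resonant monomials plus a remainder in $\cF^{s-1,2}$.

\emph{Step 3: conclusion.} Let $\Phi$ be the composition of all these automorphisms. Modulo $\cF^{-3}$, $\Phi(P_h)$ is a sum of resonant monomials of nonpositive weights. For $\eta\in L_U^\perp$, Lemma~\ref{l:monomial} gives $\{\Phi(P_h),J_\eta\}\in\cF^{-3}$. The element $I_\eta:=\Phi^{-1}(J_\eta)$ has the required properties. \qed

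\section{Invariance properties}\label{s:inv}

\subsection{The action of contact vector fields}
Let $f$ be smooth and real valued. The flow of $X_f$ preserves $D$. Hence $[X_f,\cdot]$ preserves $\cD$ and induces a derivation $\cL_f$ of $\cA$. Given a smooth local symplectic frame $(e_i)$, we denote by $\nabla$ the differentiation of the coefficients of a section written in terms of $E$ and the $\zeta(e_i)$.

\begin{lemm}\label{l:Lie}
There is a smooth quadratic section $m$, depending on $f$ and on the frame, such that
$$\cL_f\bp=\nabla_{X_f}\bp-X(f)(\bp-W)-\delta_\bp m .$$
\end{lemm}

\begin{proof}
The Lie derivatives along $X_f$ of $\alpha$ and of $d\alpha|_D$ are $X(f)\alpha$ and $X(f)d\alpha|_D$. The first fact gives $\alpha([X_f,X])=-X(f)$, and so $\cL_fE=-X(f)E$. The second shows that the map $e_i\mapsto[X_f,e_i]+\frac12X(f)e_i$ belongs to $\mathfrak{sp}(D)$. So there is a quadratic $m$ with
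$$\cL_f\zeta(e_i)=\delta_m\zeta(e_i)-\tfrac12X(f)\zeta(e_i).$$
Now $\bp-W$ is the sum of a quadratic element and of $QE$, and $\delta_m\bp=-\delta_\bp m$.
\end{proof}

In a Darboux chart $O$ and for $f\in C_c^\infty(O)$, the operator
$$S_f:=\tfrac hiX_f=f\sigma-\sum\epsilon_{ij}Z_i(f)\zeta_j$$
lies in $\cF^1$ and has symbol $f$. Its bracket $\{P_h,S_f\}=-[X_f,P_h]$ lies in $\cF^0$, with symbol $-\cL_f\bp$. Similarly, $\{P_h,\sigma\}\in\cF^0$ has symbol $-\cL_1\bp$ on $O$.

\subsection{A conservation law valid for every metric}
Define a measurable one-form on $\M$ by
$$\kappa_q(u):=\Gamma_q\big(\nabla_u(\bp-W)\big).$$
Changing the frame modifies $\nabla_u\bp$ by a term $\delta_m\bp=-\delta_\bp m$. By Corollary~\ref{c:fast}, $\kappa$ is therefore independent of the frame. Where the multiplicities are locally constant, $\kappa_q=\int dF_v(q)\,d\mu_q(v)$. In general, the Cauchy--Schwarz inequality and \eqref{e:coercive} give
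\begin{equation}\label{e:kappa}
|\kappa_q|\leq C\int|v|\,d\mu_q(v)\leq C'|\lambda_0-W(q)| .
\end{equation}

\begin{prop}\label{p:conservation}
For every $f\in C^\infty(\M)$,
$$\int_\M\Big((\lambda_0-W)X(f)-(\kappa+dW)(X_f)\Big)\,d\nu_\infty=0 .$$
\end{prop}

\begin{proof}
By linearity, we may assume that $f$ is real and supported in a chart. Lemma~\ref{l:key} with $B=S_f$ gives $\Gamma(\cL_f\bp)=0$. We conclude with Lemma~\ref{l:Lie}, Corollary~\ref{c:fast} and the identity $\Gamma_q(\bp)=\lambda_0$.
\end{proof}

\subsection{The transport equation outside $\cR$}
Set $\cH(q,v):=F_v(q)+W(q)$. On $(\M\setminus\cR)\times\R^{1+d}$, consider the vector field
$$\mathcal X:=F_vX-\Omega_\cH-X(\cH)\,v\cdot\partial_v ,$$
where $v$ is treated as a parameter in $\Omega_\cH$ and in $X(\cH)$.

\begin{prop}\label{p:transport}
Let $U$ be a component of $\M\setminus\cR$. Let $b\in C^1(U\times\R^{1+d})$ vanish for $q$ outside a compact subset of $U$, and be invariant under the translations of $n$ by $L_U$. Then
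$$\int\big(\mathcal X(b)-X(\cH)\,b\big)\,d\mu_\infty=0 .$$
\end{prop}

\begin{proof}
We use a partition of unity and $C^1$ approximation by polynomials on the compact support of $\mu_\infty$. It is then enough to treat $b=f(q)b_0(v)$, where $f\in C_c^\infty(O)$ is real, $O$ is as in Proposition~\ref{p:normal}, and
$$b_0=E^{N-l}\prod_{i=1}^l(\eta_i\cdot n),\qquad\eta_i\in L_U^\perp,\quad0\leq l\leq N.$$
The element $K:=h^{N-l}I_{\eta_1}\cdots I_{\eta_l}$ lies in $\cF^{-N}$ and has symbol $b_0$. By Proposition~\ref{p:normal}, $\{P_h,K\}\in\cF^{-N-2}$. Let $B:=S_f\,\sigma^NK\in\cF^1$. Its coefficients are supported in $\supp f$, and
$$\{P_h,B\}=\{P_h,S_f\}\sigma^NK+S_f\{P_h,\sigma^N\}K+S_f\sigma^N\{P_h,K\}.$$
The first two terms are in $\cF^0$ and the third is in $\cF^{-1}$. Lemma~\ref{l:key} yields
$$\Gamma\big((\cL_f\bp+Nf\cL_1\bp)\,b_0\big)=0.$$

We now apply Lemma~\ref{l:Lie} in a smooth adapted frame. Since $\delta_\bp b_0=0$, we have $(\delta_\bp m)b_0=\delta_\bp(mb_0)$, and Corollary~\ref{c:fast} disposes of these terms. The derivatives of $\omega$ take values in $L_U^\perp$. So the remaining terms are polynomials in $E$ and $n$ that do not depend on the adapted basis, and Proposition~\ref{p:support} gives
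$$\int\big(X_f(\cH)-X(f)F_v+NfX(\cH)\big)\,b_0\,d\mu_\infty=0 .$$
This is the claim, because $X_f(\cH)=fX(\cH)+\Omega_\cH(f)$ and $v\cdot\partial_vb_0=Nb_0$.
\end{proof}

\section{From $\mu_\infty$ to the decomposition of $\nu_\infty$}\label{s:proof}

We now deduce Theorem~\ref{t:main} from Propositions~\ref{p:support}, \ref{p:conservation} and~\ref{p:transport}.

\subsection{The turning set}
Apply Proposition~\ref{p:conservation} to $f=a\,\chi((W-\lambda_0)/\delta)$, where $\chi\in C_c^\infty(\R)$ equals $1$ near $0$. One has
$$X_f=\chi X_a-\delta^{-1}a\chi'\,\Omega_W.$$
By \eqref{e:kappa}, the functions $(\lambda_0-W)X(f)$ and $\kappa(X_f)$ are uniformly bounded and tend pointwise to $0$ as $\delta\to0$. Since $\Omega_W(W)=0$, we also have $dW(X_f)=\chi X_a(W)\to\mathbf 1_\cZ X_a(W)$. Dominated convergence gives $\int X_a(W)\,d\nu_\cZ=0$. Every contact vector field is of the form $X_a$, so part (2) is proved.

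\subsection{The other components}
Let $U$ be a component of $\M\setminus\cR$, let $\Pi$ be the orthogonal projection on $L_U^\perp$, and set $\bar v:=(E,\Pi n)$. On $U$, we have $F_v=F_{\bar v}$.

Take $a\in C_c^1(U\setminus\cZ)$. Over $\supp a$, the vector $\bar v$ stays away from $0$ on the support of $\mu_\infty$. For $\varphi$ smooth on the unit sphere, we may thus use
$$b=a(q)\,|\bar v|^{-1}\varphi(\bar v/|\bar v|)$$
in Proposition~\ref{p:transport}. As $v\cdot\partial_vb=-b$, the two terms containing $X(\cH)$ cancel. Moreover $F_v(q)=\lambda_0-W(q)$ almost everywhere for $\mu_\infty$, and at such points $F_vX-\Omega_\cH=Y_{F_v}$. Hence
\begin{equation}\label{e:ray}
\int\varphi(\bar v/|\bar v|)\,|\bar v|^{-1}\,Y_{F_v}(a)\,d\mu_\infty=0 .
\end{equation}
This identity extends to all bounded Borel functions $\varphi$.

We now give a label to each point $(q,v)$ with $q\in U$ and $v\in\mathbb F\setminus\{0\}$.
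\begin{itemize}
\item If $\pm E>0$, the label is $(\pm,k)$, where $k\in\Z_+^d$ is the first index in lexicographic order such that $\Pi(2k_1+1,\dots,2k_d+1)=\Pi n/|E|$. Then $F_v=E(\pm\Lambda_k+Q)$ on $U$, and $E/|\bar v|$ is a nonzero constant determined by the label.
\item If $E=0$, the label is the element $\theta$ of least norm in the nonempty compact convex set $\{\theta\in\Theta:\Pi\theta\in\R_+\Pi n\}$. Then $F_v=c\,\theta\cdot\omega$ on $U$, with $c/|\bar v|=1/|\Pi\theta|\geq1$.
\end{itemize}
In both cases the label is a Borel function of $\bar v/|\bar v|$. Over $\cR$, we use the same rules with $\Pi=\mathrm{Id}$.

Restrict $\mu_\infty$ to $\{q\notin\cZ\}$, where $v\neq0$. Let $\nu_k^\pm$ be the projection on $\M$ of the part with label $(\pm,k)$. Push the part $\{E=0\}$ forward to $\M\times\Theta$, and disintegrate it as $d\overline\nu_\theta(q)\,d\varrho(\theta)$. This gives \eqref{e:dec}.

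Since $Y_F$ is linear in $F$, identity \eqref{e:ray} implies
$$\int Y_{\pm\Lambda_k+Q}(a)\,d\nu_k^\pm=0\qquad\text{and}\qquad\int_\Theta\varphi(\theta)\int Y_{\theta\cdot\omega}(a)\,d\overline\nu_\theta\,d\varrho(\theta)=0$$
for every bounded Borel function $\varphi$ on $\Theta$. A compact subset of $\M\setminus\cR$ meets finitely many components, so the same holds for all $a\in C_c^1(\M\setminus(\cZ\cup\cR))$. Letting $a$ run over a countable dense family, we obtain \eqref{e:inv}. \qed

\section{Quantum ergodicity}\label{s:QE}

We prove Theorem~\ref{t:QE}. As $|Q|<\Lambda_0$, the operator $P_1$ is bounded from below. Let $\tau_j$ be its eigenvalues. Discarding finitely many of them, we are in the setting of \eqref{e:eigen} with $h=\tau_j^{-1/2}$ and $\lambda_h=1$. A Darboux chart contains of the order of $r^{-2d-2}$ disjoint Heisenberg balls of radius $r$. The min-max principle, applied to bump functions on these balls, gives
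\begin{equation}\label{e:minmax}
\tau_N^{d+1}\leq CN .
\end{equation}

\begin{lemm}\label{l:Weyl}
Let $\phi$ be smooth and compactly supported in a Darboux chart. There is a function $\eta$, with $\eta(\varepsilon)\to0$ as $\varepsilon\to0$, such that for $\tau\geq1$,
$$\sum_{\tau_j\leq\tau}|\phi\psi_j(q)|^2\leq C\tau^{d+1},\qquad\sum_{\tau_j\leq\tau}\big\|\mathbf 1_{|\partial_t|\leq\varepsilon\tau}\,\phi\psi_j\big\|^2\leq C\eta(\varepsilon)\tau^{d+1}.$$
\end{lemm}

\begin{proof}
Let $A:=(1-\tau^{-1}\sum Z_i^2)^{d+1}$. By \eqref{e:max}, $A\phi$ is bounded on the span of the $\psi_j$ with $\tau_j\leq\tau$, uniformly in $\tau$. The operator $K_\varepsilon:=\mathbf 1_{|\partial_t|\leq\varepsilon\tau}A^{-1}$ is a convolution on the Heisenberg group. By the Plancherel formula, its kernel has squared $L^2$ norm $\eta(\varepsilon)\tau^{d+1}$, with
$$\eta(\varepsilon)=c_d\sum_{k\in\Z_+^d}\int_0^\varepsilon\big(1+(2|k|+d)r\big)^{-2d-2}r^d\,dr .$$
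This is finite for $\varepsilon=\infty$ and tends to $0$ with $\varepsilon$. The first bound follows by writing $\phi=K_\infty A\phi$. For the second, write $\mathbf 1_{|\partial_t|\leq\varepsilon\tau}\phi=(K_\varepsilon\mathbf 1_{\supp\phi})A\phi$ and take Hilbert--Schmidt norms.
\end{proof}

Here $U=\M$. Choose a countable family of operators $A_i\in\cD$ representing the sections $f\,b_0(E,\Pi n)$, where $b_0$ is a monomial and $f$ runs over a dense set of smooth functions. The points $\gamma_j:=(\langle A_i\psi_j,\psi_j\rangle)_i$ lie in a compact product of discs.

Each accumulation point of $(\gamma_j)$ is the list of moments of a unique measure $\mu$, supported in a fixed compact subset of $\M\times\R\times L_U^\perp$. Indeed, $\mu$ is the sum of the image of $\mu_\infty$ and of an image of $w$, the latter being carried by $\{E=0\}$. In particular, $\nu$ and the $\nu_k^\pm$ are Borel functions of $\mu$. If $\mu(\{E=0\})=0$, then $\nu=\sum(\nu_k^++\nu_k^-)$.

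Let $\mathbb P$ be any weak limit of the measures $N^{-1}\sum_{j\leq N}\delta_{\gamma_j}$, and let $\mathbb E$ be the corresponding expectation. The measure $\mathbb P$ is carried by the accumulation points. By \eqref{e:minmax} and the first bound of Lemma~\ref{l:Weyl}, $\mathbb E\nu\leq C\vol$.

Next, consider the spectral measures of $E$ in the states $\phi\psi_j$. Their averages over $j\leq N$ converge, by the method of moments, to the $E$-marginal of $|\phi|^2\,\mathbb E\mu$, up to a smooth positive factor that accounts for the density. The second bound of Lemma~\ref{l:Weyl} and a partition of unity then give $\mathbb E\mu(\{|E|<\varepsilon\})\leq C\eta(\varepsilon)$. So $\mu(\{E=0\})=0$ almost surely.

Let $F=\pm\Lambda_k+Q$. For any event $S$, the measure $\mathbb E(\mathbf 1_S\nu_k^\pm)$ is absolutely continuous. By Theorem~\ref{t:main}, it is invariant under $X_F$. By ergodicity, it is a multiple of $m_F$. As $S$ is arbitrary, $\nu_k^\pm$ is almost surely a multiple of $m_F$. Therefore $\nu\in\mathcal K$ almost surely.

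This holds for every limit $\mathbb P$. Hence the Ces\`aro means of the distance from $|\psi_j|^2\vol$ to $\mathcal K$, for a metric defining the weak topology, tend to $0$. This distance thus tends to $0$ along a subsequence of density one. \qed

\section{The case of a resonant nilmanifold}\label{s:example}

We prove Theorem~\ref{t:counter}. The idea is to couple two Landau levels at a resonance, and to tune the coupling so that infinitely many eigenvalues are exactly double.

\subsection{The model}
Let $d=2$. Let $\M$ be the quotient of $\R^5$ by the maps
$$(x,y,t)\mapsto(x+l,\ y+2\pi l',\ t+l\cdot y+2\pi l''),\qquad l,l'\in\Z^2,\ l''\in\Z,$$
with $\alpha=dt-x\cdot dy$ and the Lebesgue measure. Let $S$ and $c$ be smooth real $1$-periodic functions, with $S(x)=x$ near $0$. We take the metric for which
$$-\DsR=-\sum_{j=1}^2\big(Z_ja_jZ_j+a_jZ_{2+j}^2\big)-c(x_2)S(x_1)^2Z_3Z_4,$$
where $a_1=1+S(x_1)$ and $a_2=3+S(x_1)$.

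The function $c$ will be bounded by a constant independent of $S$. We choose $\|S\|_{C^0}$ so small that the cometric lies between $0.95$ and $1.05$ times the one obtained for $S=0$, and that $|\omega_1-1|,|\omega_2-3|\leq1/10$. If $|\ell|\leq4$ and $\ell\cdot\omega$ vanishes somewhere, then $|\ell_1+3\ell_2|<1$. So the only resonance of order at most $4$ is $3\omega_1=\omega_2$. Since $\omega_j=a_j+O(x_1^2)$, we have
\begin{equation}\label{e:slope}
Z_1\omega_1=Z_1\omega_2=1\quad\text{on }\{x_1=0\}.
\end{equation}

Let $N\geq1$ and $m\geq0$ be integers, let $p\in N^{-1}\Z$, and put $\varepsilon:=N^{-1/2}$. For $u\in L^2(\R^2)$, set
$$u^\sharp:=N^{1/2}e^{i(Nt-my_1-Npy_2)}\,u\big(N^{1/2}(x_1-m/N),\,N^{1/2}(x_2-p)\big),$$
$$T_mu(x,y,t):=(2\pi)^{-3/2}\sum_{l\in\Z^2}u^\sharp(x+l,y,t+l\cdot y).$$
Then $T_m$ is an isometry into $L^2(\M)$, and $-\DsR T_m=NT_mH$. Here $H=H(N,m,p)$ acts in the variables $(r_1,r_2)$ by
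$$H=\sum_{j=1}^2\big(D_ja_jD_j+a_jr_j^2\big)+c(p+\varepsilon r_2)S(x_1)^2r_1r_2,$$
with $D_j=-i\partial_{r_j}$ and $x_1=\varepsilon r_1+\varepsilon^2m$. By hypoellipticity, $T_m$ maps eigenfunctions of $H$ to smooth eigenfunctions of $-\DsR$.

\subsection{An avoided crossing}
Let $h_j:=D_j^2+r_j^2$ and $H_0:=h_1+3h_2$. The spectrum of $H_0$ consists of the even integers $\geq4$. The eigenvalue $10$ is double, with basis $(\varphi_3\otimes\varphi_0,\varphi_0\otimes\varphi_1)$, where $\varphi_k$ are the Hermite functions. We identify this eigenspace with $\C^2$.

\begin{lemm}\label{l:crossing}
There are absolute real constants $b_0\neq0$, $b_1$ and $b_2$ with the following property. Let $e_-(m,s)\leq e_+(m,s)$ be the eigenvalues of
$$M(m,s):=\begin{pmatrix}8m+b_1&b_0s\\b_0s&4m+b_2\end{pmatrix},$$
and let $\xi_\pm(m,s)$ be unit eigenvectors. Then $H$ has exactly two eigenvalues in $[9,11]$. They are
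$$10+\varepsilon^2e_\pm(m,c(p))+O(\varepsilon^3),$$
with normalized eigenfunctions $\xi_\pm(m,c(p))+O(\varepsilon)$. For fixed $m$, the remainders are uniform in $p$ and in $c$, provided that $c$ stays bounded in $C^1$ and bounded away from $0$.
\end{lemm}

\begin{proof}
As quadratic forms, $0.95H_0\leq H\leq1.05H_0$. The number of eigenvalues in $[9,11]$ follows from the min-max principle. On any fixed Schwartz function, $H=H_0+\varepsilon H_1+\varepsilon^2H_2+O(\varepsilon^3)$ in $L^2$, with
$$H_1=D_1r_1D_1+r_1^3+r_1h_2,\qquad H_2=m(h_1+h_2)+c(p)\,r_1^3r_2 .$$
Let $\Pi_0$ be the projector on $\ker(H_0-10)$, and let $G$ be the inverse of $H_0-10$ on its orthogonal complement, extended by $0$. The operator $H_1$ is odd in $r_1$ and commutes with $h_2$. Hence $\Pi_0H_1\Pi_0=0$, and $-\Pi_0H_1GH_1\Pi_0$ is a diagonal matrix $\operatorname{diag}(b_1,b_2)$. It follows that
$$\Pi_0(H_2-H_1GH_1)\Pi_0=M(m,c(p)),\qquad b_0=\langle r^3\varphi_0,\varphi_3\rangle\langle r\varphi_0,\varphi_1\rangle\neq0.$$
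For $\xi=\xi_\pm(m,c(p))$, the function
$$\xi-\varepsilon GH_1\xi-\varepsilon^2G(H_2-H_1GH_1)\xi$$
is then a quasimode for the value $10+\varepsilon^2e_\pm$, with error $O(\varepsilon^3)$. Since $e_+-e_-\geq2|b_0c(p)|$, the lemma follows from the spectral theorem.
\end{proof}

Fix $m\geq1$ so large that $e_-(m,0)>e_+(0,0)$. The function
$$\mathsf d(s):=e_+(0,s)-e_-(m,s)$$
increases strictly on $\R_+$ from a negative value to $+\infty$. Let $c_0>0$ be its zero. We claim that
\begin{equation}\label{e:overlap}
\langle\xi_-(m,c_0),\xi_+(0,c_0)\rangle\neq0 .
\end{equation}
Otherwise $M(m,c_0)$ and $M(0,c_0)$ would have a common eigenbasis. Then $M(0,c_0)$ would commute with $\operatorname{diag}(8,4)$, which is impossible because $b_0c_0\neq0$.

\subsection{Creating double eigenvalues}
For $l\geq2$, choose smooth $1$-periodic functions $0\leq\chi_l\leq1$ with disjoint supports and $\chi_l(2^{-l})=1$. Choose $0<\delta_l\leq c_0/2$ with $\delta_l\|\chi_l\|_{C^l}\leq2^{-l}$. To a point $\mathbf s=(s_l)_{l\geq2}$ of the Hilbert cube $\prod_{l\geq2}[-1,1]$ we associate the smooth function
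$$c:=c_0+\sum_{l\geq2}s_l\delta_l\chi_l .$$
For $N_l\in2^l\Z$ positive, let $\mathsf d_l(\mathbf s)$ be the upper eigenvalue of $H(N_l,0,2^{-l})$ in $[9,11]$ minus the lower eigenvalue of $H(N_l,m,2^{-l})$ in $[9,11]$. By the min-max principle, $\mathsf d_l$ is continuous on the cube. By Lemma~\ref{l:crossing},
$$N_l\,\mathsf d_l(\mathbf s)=\mathsf d(c_0+s_l\delta_l)+O(N_l^{-1/2}),$$
uniformly in $\mathbf s$. We fix $N_l>2m$ so large that $\mathsf d_l(\mathbf s)$ has the sign of $s_l$ whenever $s_l=\pm1$.

Consider the map sending $\mathbf s$ to the sequence $(s_l-\mathsf d_l(\mathbf s))_l$, each entry being truncated to $[-1,1]$. It is a continuous map of the cube into itself, so it has a fixed point by Schauder's theorem. The sign condition excludes $s_l=\pm1$ at a fixed point. Therefore $\mathsf d_l(\mathbf s)=0$ for all $l$. This choice of $\mathbf s$ defines our metric.

\subsection{Conclusion}
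Let $u_l$ and $u_l'$ be the normalized eigenfunctions of $H(N_l,0,2^{-l})$ and $H(N_l,m,2^{-l})$ for their common eigenvalue. The functions $T_0u_l$ and $T_mu_l'$ have no Fourier mode in $y_1$ in common. Thus
$$\psi_l:=\tfrac1{\sqrt2}\big(T_0u_l+T_mu_l'\big)$$
is a normalized eigenfunction of $-\DsR$, with eigenvalue $h_l^{-2}\sim10N_l$. Since $-ih_lX\psi_l=h_lN_l\psi_l$ and $h_lN_l\to\infty$, we have $w=0$. So any quantum limit of this sequence satisfies $\nu=\nu_\infty$.

As $c(2^{-l})\to c_0$, we may choose the phases so that $u_l\to\xi_+(0,c_0)$ and $u_l'\to\xi_-(m,c_0)$ in $L^2$. It follows that $\nu$ is carried by $\{x_1=0\}$. Integrating first in $y$, and using $N_l>2m$ and \eqref{e:overlap}, we also find
\begin{equation}\label{e:nonuniform}
\int e^{imy_1}\,d\nu=\tfrac12\langle\xi_-(m,c_0),\xi_+(0,c_0)\rangle\neq0 .
\end{equation}

Suppose that $\nu$ has a decomposition \eqref{e:dec} in which \eqref{e:inv} holds for all $a\in C^1(\M)$. Here $\cZ=\emptyset$, and almost all the components are carried by $\{x_1=0\}$. On this set,
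$$Y_F(e^{imy_1})=-im\,Z_1(F)\,e^{imy_1}.$$
By \eqref{e:slope}, $Z_1(F)$ is a nonzero constant there, both for $F=\theta\cdot\omega$ and for $F=\pm\Lambda_k$. So $e^{imy_1}$ has zero integral against almost every component, hence against $\nu$. This contradicts \eqref{e:nonuniform} and proves Theorem~\ref{t:counter}. \qed

\appendix

\section{A priori estimates}\label{a:apriori}

Let $\cL:=P_1-W$, so that $P_h=h^2\cL+W$. Fix finitely many vector fields spanning $D$. Let $\|u\|_N$ be the sum of the $L^2$ norms of the derivatives of $u$ of order at most $N$ along these fields.

In the Schr\"odinger representation with central parameter $E\neq0$, the model operator of $\cL$ at $q$ has eigenvalues $|E|\Lambda_k(q)+EQ(q)$. So \eqref{e:H} is the Rockland condition for $\cL$. We use the following result, for which we refer to \cite[\S18]{BG} and \cite[Ch.~3 and \S5.5]{Po}.

\begin{theo}
Under \eqref{e:H}, the operator $\cL$ has a parametrix of order $-2$ in the Heisenberg calculus. In particular it is hypoelliptic and, for every $N\geq0$ and $u\in C^\infty(\M)$,
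\begin{equation}\label{e:max}
\|u\|_{N+2}\leq C_N\big(\|\cL u\|_N+\|u\|_0\big).
\end{equation}
\end{theo}

\begin{lemm}\label{l:apriori}
For every sequence \eqref{e:eigen} and every $A\in\cD$, one has $\|A\psi_h\|_{L^2}=O(1)$. Moreover, there is $C$ such that, for all $u\in C^\infty(\M)$,
\begin{equation}\label{e:Eest}
\|Eu\|_{L^2}\leq C\big(\|(P_h-\lambda_h)u\|_{L^2}+\|u\|_{L^2}\big).
\end{equation}
\end{lemm}

\begin{proof}
We have $\cL\psi_h=h^{-2}(\lambda_h-W)\psi_h$. So \eqref{e:max} gives $\|\psi_h\|_N=O(h^{-N})$ for even $N$, by induction. The odd case follows from $\|u\|_{N+1}^2\leq C\|u\|_N\|u\|_{N+2}$, which is an integration by parts. This proves the first claim. Since $\|Xu\|_{L^2}\leq C\|u\|_2$, estimate \eqref{e:Eest} follows from \eqref{e:max} with $N=0$.
\end{proof}

\end{document}
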